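\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\vspace{.1in}\noindent{\em #1}}
\begin{document}
\title{A problem of George P\'olya}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We find the order of magnitude of the best constant in P\'olya's
comparison of the maximum modulus of an entire function with the number
of its zeros. For large non-integer order $\rho$, this constant exceeds
$\pi/|\sin\pi\rho|$ by a quantity comparable to $\sqrt{\log\rho}$.

2020 MSC 30D20, 30D35, 31A05. Keywords: entire functions,
subharmonic functions, Cauchy integral.
\end{abstract}

For an entire function $f$, let $M(r)$ be the maximum modulus, $n(r)$ the
number of zeros in $|z|\leq r$, and $N(r)$ the integrated counting
function of the zeros. The following question goes back to P\'olya's
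paper of 1923 \cite{P}; see Shea and Wainger \cite{SW}.
\vspace{.1in}

{\em
\noindent
Problem. For non-integer $\rho$, put
$$P(\rho)=\sup_f\,\liminf_{r\to\infty}\frac{\log M(r)}{n(r)},$$
where $f$ runs over entire functions of order $\rho$.
How large is $P(\rho)$ when $\rho$ is large?}
\vspace{.1in}

Lindel\"of's canonical product with zeros $j^{1/\rho}$ has
$n(r)\sim\rho N(r)\sim r^\rho$ and
$\log M(r)\sim\pi r^\rho/|\sin\pi\rho|$. Valiron \cite{V} and P\'olya
proved that it is extremal when $\rho<1$. For $\rho>1$ their method gives
$$\frac{\pi}{|\sin\pi\rho|}\leq P(\rho)\leq
\frac{\pi}{|\sin\pi\rho|}+C\log(2\rho).$$
Shea and Wainger obtained the bound $C/|\sin\pi\rho|$ for functions whose
zeros lie on one ray. Miles and Shea \cite{MS} showed that Lindel\"of's
functions are extremal, for all orders, in the comparison of $N(r)$ with
the $L^2$ mean of $\log|f|$. To my knowledge, the gap between a constant
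and $\log\rho$ has remained open. We show that neither end is correct.
\vspace{.1in}

\noindent
{\bf Theorem.}
{\em There are positive absolute constants $c,C,\rho_0$ with the following
properties. If $\rho>1$ is not an integer, and $f$ is an entire function
of lower order at most $\rho$ and order at least $\rho$, then
\begin{equation}\label{upper}
\liminf_{r\to\infty}\frac{\log M(r)}{n(r)}\leq
\frac{\pi}{|\sin\pi\rho|}+C\sqrt{\log(2\rho)}.
\end{equation}
For every non-integer $\rho>\rho_0$ there is an entire function of
order $\rho$ with
\begin{equation}\label{lower}
\liminf_{r\to\infty}\frac{\log M(r)}{n(r)}\geq
\frac{\pi}{|\sin\pi\rho|}+c\sqrt{\log(2\rho)}.
\end{equation}
Both statements also hold with $\rho N(r)$ in place of $n(r)$.}
\vspace{.1in}

The proof of (\ref{upper}) follows the plan of Eremenko's solution of a
problem of Saks \cite{E}: rescale, pass to a subharmonic limit which keeps
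the one-sided bounds, and contradict an inequality satisfied by functions
of the given order in the whole plane. (Such limits were used in value
distribution by Anderson and Baernstein and by Azarin.) In \cite{E} the
inequality concerns the Phragm\'en--Lindel\"of indicator. Its place is
taken here by (\ref{main}) below, which we prove by the symmetrization
of Melnikov and Verdera \cite{M,MV}. The examples use Garnett's
four-corner Cantor set. Square root growth of the Cauchy integral in the
number of scales is known from \cite{MTV,ENV}, and from the work of
Anderson and Eiderman on logarithmic derivatives of polynomials \cite{AE}.
\vspace{.1in}

{\em Proof.}
The letters $c,C$ and the symbol $O$ refer to absolute constants, while
$C_\rho$ may depend on $\rho$. Let $q=[\rho]$, let $p$ be an integer
nearest to $\rho$, and put
$$\eta=|\rho-p|,\quad\varepsilon=\operatorname{sign}(\rho-p),\quad
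\delta=1/\rho,\quad L=\log(2\rho).$$
Then $4\delta<2\pi/p<10\delta$. As $\pi/|\sin\pi\rho|=1/\eta+O(1)$, it is
enough to prove the Theorem with $1/\eta$ as the first term.

We work on the cylinder $Z=\mathbb C/2\pi i\mathbb Z$. Its points are
written as $\zeta=t+i\theta$ with $|\theta|\leq\pi$, so $|\zeta|$ is the
distance to $0$. Put
$$E(z)=(1-z)\exp(z+\dots+z^q/q),\qquad
K(\zeta)=\rho e^{-\rho t}\log|E(e^\zeta)|.$$
Let $\phi(t)=\rho e^{-\rho t}$ for $t\geq0$, and $\phi(t)=0$ for $t<0$.

Let $\nu$ be a positive measure on $Z$ whose masses on the bands
$s\leq t\leq s+1$ are bounded, and let $\mu$ be the image of
$\rho e^{\rho t}d\nu$ under the exponential map. The {\em potential}
of $\nu$ is the subharmonic function
$$u(z)=\int\log|E(z/z')|\,d\mu(z'),\qquad
e^{-\rho t}u(e^\zeta)=K*\nu(\zeta).$$
Write $B_u(r)=\max_{|z|=r}u$, $n_u(r)=\mu\{|z|\leq r\}$ and
$N_u(r)=\int_0^rn_u(s)\,ds/s$, and set
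\begin{align*}
b(t)&=e^{-\rho t}B_u(e^t)=\max_\theta K*\nu(t+i\theta),\\
m(t)&=e^{-\rho t}n_u(e^t)=\int\phi(t-\re\xi)\,d\nu(\xi),\\
m^*(t)&=\rho e^{-\rho t}N_u(e^t)=m*\phi(t).
\end{align*}
The mean of $u$ on $|z|=r$ is $N_u(r)$, so $b\geq0$. We indicate the
measure by a subscript when necessary.

\step{1. The kernel.}
Let $\ell(t)=e^{-\eta|t|}$ for $\varepsilon t>0$, and $\ell(t)=0$
otherwise. This function has integral $1/\eta$ and total variation $2$. Put
$$k(\zeta)=(1-|\zeta|)^+\frac{\overline\zeta}{\delta^2+|\zeta|^2},\qquad
w(t)=e^{-|t|/2}\left(1+\frac{\delta}{\delta^2+t^2}\right).$$
Then $\int w\leq C$, the function $k$ is odd, and
\begin{equation}\label{k}
|k(\zeta)|\leq\frac{2|\zeta|}{(\delta+|\zeta|)^2},\qquad
|\nabla k(\zeta)|\leq\frac{C}{(\delta+|\zeta|)^2}.
\end{equation}
We claim that
\begin{equation}\label{K}
K(\zeta)=\varepsilon\,(\ell*\phi)(t)\cos p\theta
+\re\bigl(e^{ip\theta}k(\zeta)\bigr)+R(\zeta),
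\end{equation}
where $R\leq Cw(t)$ everywhere, and $|R|\leq Cw(t)$ for
$|\zeta|\geq\delta$. In particular, $K\leq C_\rho e^{-\eta|t|}$.

If $|\zeta|<4\delta$, then $\sum_{j\leq q}e^{j\zeta}/j=\log\rho+O(1)$, so
$\log|E(e^\zeta)|=\log(\rho|\zeta|)+O(1)$. Here $w\geq c\rho$,
$|k|\leq\rho$ and $0\leq\ell*\phi\leq1$, and the claim follows.

Let $|\zeta|\geq4\delta$. By continuity we may take $\theta\neq0$.
Integration of $E'(z)/E(z)=z^q/(z-1)$ along a radius gives
$$K(\zeta)=\re\left(e^{ip\theta}\int_0^\infty G(\zeta-s)\phi(s)\,ds\right),
\qquad G(\zeta)=e^{(p-\rho)t}\,\frac{e^{(q+1-p)\zeta}}{e^\zeta-1}.$$
Considering $t\geq1$, $t\leq-1$ and $|t|<1$ separately, we see that
$$G(\zeta)=\varepsilon\ell(t)+\kappa(\zeta)+O(e^{-|t|/2}),\qquad
\kappa(\zeta)=(1-|\zeta|)^+/\zeta.$$
Convolution with $\phi$ at most doubles $e^{-|t|/2}$. It remains to show
that the integral $I=\int_0^\infty\kappa(\zeta-s)\phi(s)\,ds$ equals
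$k(\zeta)+O(w(t))$.

Suppose that $|t|\leq2$. For $s\leq|\zeta|/2$ we have
$\kappa(\zeta-s)=\kappa(\zeta)+O(s/|\zeta|^2)$. The values $s>|\zeta|/2$
with $|\zeta-s|\geq\delta$ contribute $O(\rho e^{-\rho|\zeta|/2})$.
The remaining values, if any, form an interval centered at
$t>|\zeta|/2$, on which
$$\kappa(\zeta-s)\phi(s)=\rho e^{-\rho t}\bigl((\zeta-s)^{-1}+O(\rho)\bigr).$$
The integral of $(\zeta-s)^{-1}$ over such an interval has modulus at most
$\pi$, so the contribution is $O(\rho e^{-\rho t})$. Altogether
$$I=\kappa(\zeta)+O(\delta/|\zeta|^2)=k(\zeta)+O(w(t)).$$
If $t>2$, then $k=0$, only $s>t-1$ contribute, and the same estimates give
$I=O(\rho e^{-\rho(t-1)})=O(e^{-t})$. If $t<-2$, then $I=k=0$.
This proves (\ref{K}).

\step{2. An integral inequality.}
In this step $\nu$ has compact support. Put
$$\Phi=k*(e^{-ip\theta}\nu),\qquad H(t)=\max_\theta|\Phi(t+i\theta)|.$$
We first prove that, in the norm of $L^3(\mathbb R)$,
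\begin{equation}\label{H}
\|H\|_3\leq C\sqrt L\,\|m\|_3.
\end{equation}
Split $k$ into its real and imaginary parts, and $e^{-ip\theta}\nu$ into
four positive measures not exceeding $\nu$. Thus in proving (\ref{H}) we may
suppose that $\Phi=k*\nu\not\equiv0$, where $k$ is real, odd, vanishes for
$|\zeta|\geq1$, and satisfies (\ref{k}). For $x,y,z\in Z$ put
$$\Pi=k(x-y)k(x-z)+k(y-x)k(y-z)+k(z-x)k(z-y).$$
Let $d$ be the largest of the three mutual distances. Then $\Pi=0$ for
$d>2$. If $|x-y|$ is the smallest distance, the other two are at least
$d/2$, and
$$|k(x-z)-k(y-z)|\leq C|x-y|/(\delta+d)^2.$$
This follows from the second inequality in (\ref{k}) when $|x-y|\leq d/4$,
and from the first one otherwise. As $k$ is odd, we conclude that
$|\Pi|\leq C(\delta+d)^{-2}$.

Let $\lambda$ be a positive measure with compact support, and
$r\geq\delta$. The $\lambda$-mass of the band $s\leq t\leq s+2r$ is at most
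$2\int_s^{s+3r}m_\lambda$. A triple with $d\leq r$ lies in this band for a
set of $s$ of length at least $r$. So by H\"older's inequality
$$(\lambda\times\lambda\times\lambda)\{d\leq r\}\leq
\frac8r\int\left(\int_s^{s+3r}m_\lambda\right)^3ds
\leq Cr^2\|m_\lambda\|_3^3.$$
Summing over the $O(L)$ values $r=2^j\delta\leq4$, $j\geq0$, we obtain
\begin{equation}\label{W}
W:=\iiint|\Pi|\,d\lambda\,d\lambda\,d\lambda\leq CL\|m_\lambda\|_3^3.
\end{equation}

Choose a Borel function $\theta(t)$ with $|\Phi(t+i\theta(t))|=H(t)$.
Put $h=H\|m\|_3/\|H\|_3$, let $\sigma$ be the image of $h\,dt$ under
$t\mapsto t+i\theta(t)$, and take $\lambda=\nu+\sigma$. Since
$m_\sigma=h*\phi$, we have $\|m_\lambda\|_3\leq2\|m\|_3$. Set
$$\alpha^2=\int(k*\nu)^2d\sigma,\qquad\beta^2=\int(k*\sigma)^2d\nu.$$
Integration of $\Pi$ against $\nu\times\nu\times\nu$ and
$\sigma\times\nu\times\nu$ gives
$$3\int(k*\nu)^2d\nu\leq W,\qquad
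\alpha^2+2\int(k*\nu)(k*\sigma)\,d\nu\leq W.$$
Hence $\alpha^2\leq W+2\beta\sqrt W$. By symmetry
$\beta^2\leq W+2\alpha\sqrt W$, so $\max(\alpha,\beta)\leq3\sqrt W$.
But $\alpha^2=\|H\|_3^2\|m\|_3$, and (\ref{H}) follows from (\ref{W}).

We return to the original $k$. Since $w(t)\leq Cw(t-s)$ for
$0\leq s\leq\delta$, we have $w\leq Cw*\phi$, and (\ref{K}) gives
$$b\leq\ell*m+H+Cw*m.$$
Further, $\|\ell-\ell*\phi\|_1\leq2\delta$, so
$\|\ell*m\|_3\leq\eta^{-1}\|m^*\|_3+2\|m\|_3$. Finally,
$m(t)\leq e\,m^*(t+\delta)$ because $n_u$ increases. Therefore
\begin{equation}\label{main}
\|b\|_3\leq A\|m^*\|_3\leq A\|m\|_3,\qquad\mbox{where}\quad
A=1/\eta+C\sqrt L.
\end{equation}

\step{3. Rescaling.}
Let $f$ be as in the first statement, and $B(r)=\log M(r)$.
Suppose that $B(r)\geq A'n(r)$ for all large $r$, or that
$B(r)\geq A'\rho N(r)$ for all large $r$. We have to show that $A'\leq A$.

As $\rho$ lies between the lower order and the order of $B$, there are
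P\'olya peaks of order $\rho$ \cite{DS}: sequences $r_j\to\infty$ and
$\epsilon_j\to0$ such that
$$B(r_jr)\leq(1+\epsilon_j)r^\rho B(r_j),\qquad
\epsilon_j\leq r\leq1/\epsilon_j.$$
The subharmonic functions $u_j(z)=\log|f(r_jz)|/B(r_j)$ are locally
uniformly bounded above, and have maximum $1$ on the unit circle. By
\cite[Theorems 3.2.12, 3.2.13]{H}, a subsequence converges in
$L^1_{\mathrm{loc}}$ to a subharmonic function $u_0$, and
\begin{equation}\label{limit}
\limsup_{j\to\infty}\max_{|z|=r}u_j\leq\max_{|z|=r}u_0\leq r^\rho,
\qquad r>0.
\end{equation}
The Riesz measures converge weakly to the Riesz measure $\mu$ of $u_0$.
The circular means, being monotone in $r$, converge for each $r>0$.
By Jensen's formula the mean of $u_0$ on $|z|=r$ is
$\lim N(r_jr)/B(r_j)\in[0,r^\rho]$. It follows that $u_0(0)=0$ and
$\mu\{|z|\leq r\}\leq e\rho r^\rho$. So $\mu$ corresponds to a measure
$\nu$ on $Z$ with bounded $m$. Let $u$ be its potential.

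Both $u$ and $u_0$ are at most $C_\rho|z|^\rho$ and have non-negative
circular means. So the Fourier coefficients of $u-u_0$ on $|z|=r$ are
bounded by $C_\rho r^\rho$ for $0<r<\infty$. This difference is harmonic
for $z\neq0$, and $\rho$ is not an integer, so $u=u_0$. Now (\ref{limit})
with $r=1$ shows that $\nu\neq0$. It also shows that
$$b\geq A'g\quad\mbox{almost everywhere},$$
where $g=m$ or $g=m^*$, according to our assumption.

Let $b_T,g_T$ correspond to the restriction of $\nu$ to $|t|\leq T$. Then
$$b(t)\leq b_T(t)+C_\rho e^{-\eta(T-|t|)},\qquad|t|\leq T.$$
Moreover, $g_T\leq g$ everywhere, $g_T=0$ for $t<-T$, and
$g_T\leq C_\rho e^{-\eta(t-T)}$ for $t>T$. If $\|g\|_3<\infty$, then
(\ref{main}) and Fatou's lemma give
$A'\|g\|_3\leq\|b\|_3\leq A\|g\|_3$. If $\|g\|_3=\infty$, we let
$T\to\infty$ in the following consequence of (\ref{main}):
$$A'\|g\|_{L^3(-T,T)}\leq A\|g\|_{L^3(-T,T)}+C_\rho.$$
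In both cases $A'\leq A$. This proves (\ref{upper}) and its version
with $\rho N$.

\step{4. From measures to entire functions.}
For (\ref{lower}) it suffices to find a measure $\nu\neq0$, periodic in $t$
and carried by finitely many lines $\theta=\mathrm{const}$, such that
\begin{equation}\label{goal}
b\geq A_1\max(m,m^*)\quad\mbox{everywhere},
\end{equation}
with $A_1\geq1/\eta+c\sqrt L$.

Indeed, let $T$ be the period, $u$ the potential, and $n_i(r)$ the counting
functions of $\mu$ on the individual rays. Let $f$ be the canonical product
of genus $q$ whose zeros lie on these rays and have counting functions
$[n_i(r)]$. Then $f$ has order $\rho$, and $n\leq n_u$, $N\leq N_u$.
As $s\to\infty$ through integers, $e^{-\rho sT}[n_i(e^{sT}r)]$ tends to
$n_i(r)$ without exceeding it. Integration by parts and dominated
convergence give
$$e^{-\rho sT}\log|f(e^{sT}z)|\to u(z)$$
off the rays. Now $B_u(r)$ is the supremum of $u$ over the disk $|z|<r$
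with the rays removed. Hence
$\liminf_s e^{-\rho sT}\log M(e^{sT}r)\geq B_u(r)$. This is uniform for
$1\leq r\leq e^T$, since $M$ is monotone and $B_u$ is continuous.
As $B_u>0$, we get $\log M(r)\geq(1-o(1))B_u(r)$, which is what we need.

\step{5. A Cauchy matrix.}
From now on $\rho$ is large. Let $J=4^D$ be the largest power of $4$ not
exceeding $\rho/10$. The numbers
$$\omega_0=0,\quad\omega_1=1+2i,\quad\omega_2=2-i,\quad\omega_3=3+i$$
are the vertices of a square. For $0\leq j<J$ with base $4$ expansion
$j=\sum d_s4^s$, put $z_j=\sum\omega_{d_s}4^s$. Then $\re z_j=j$ and
$\delta|z_j|<1/5$. Define
$$\Gamma_{jl}=\frac1{z_j-z_l}\quad(j\neq l),\qquad\Gamma_{jj}=0,\qquad
V_{jl}=\frac1{1+(j-l)^2}+\frac1J.$$
The symmetric matrix $V$ has row sums less than $5$, so $\|V\|\leq5$.
The function $\overline z/(1+|z|^2)$ has gradient $O((1+|z|)^{-2})$ and
differs from $1/z$ by $O(|z|^{-3})$. The factor $(1-|\zeta|)^+$ changes
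$\delta k$ by $O(\delta)$. Therefore
\begin{equation}\label{discrete}
\delta k(\zeta)=\Gamma_{jl}+O(V_{jl})\quad\mbox{when}\quad
|\zeta-\delta(z_j-z_l)|\leq30\delta.
\end{equation}

Melnikov's identity \cite{M} says that the sum of
$1/\bigl((x-y)\overline{(x-z)}\bigr)$ over the six permutations of three
distinct points is the inverse square of their circumradius. Consider
triples of indices whose digits in position $s$ are $0,1,2$, and whose
higher digits agree. There are $4^{D-s-1}4^{3s}$ of them. In the basis
$\omega_1,\omega_2$, two sides of the corresponding triangle are
$4^s(1+e_1,e_2)$ and $4^s(e_3,1+e_4)$ with all $|e_i|<1/3$. Their
determinant is at least $16^s/3$, so the circumradius is at most $C4^s$.
Let $\mathbf 1=(1,\dots,1)$. Expanding the squares and summing over
$0\leq s<D$, we obtain
\begin{equation}\label{cantor}
\frac1J\sum_j|(\Gamma\mathbf1)_j|^2\geq cD\geq c'L.
\end{equation}

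\step{6. The first example.}
Put $\Lambda=\|\Gamma\|/10$, so that $\Lambda\geq c\sqrt L$ by
(\ref{cantor}). We turn this bound for the norm into a pointwise one.
The matrices $i\re\Gamma$ and $i\im\Gamma$ are Hermitian with symmetric
spectra. So one of them, which we call $S$, has an eigenvalue at least
$5\Lambda$. Let $a$ maximize
$$Q(a)=\langle Sa,a\rangle-\Lambda\sum_{j,l}V_{jl}|a_j||a_l|$$
on the unit sphere of $\mathbb C^J$. Then $Q(a)\geq0$. Put
$v_j=\sum_lV_{jl}|a_l|>0$. Multiplying $a_j$ by a real factor close to $1$
and differentiating $Q(a)/\|a\|^2$, we get
$$\re\bigl((Sa)_j\overline{a_j}\bigr)-\Lambda v_j|a_j|=Q(a)|a_j|^2\geq0.$$
Consequently
\begin{equation}\label{point}
\max\bigl\{|(\Gamma a)_j|,|(\overline\Gamma a)_j|\bigr\}\geq|(Sa)_j|
\geq\Lambda v_j\quad\mbox{whenever}\quad a_j\neq0.
\end{equation}

For each $j$ with $a_j\neq0$ choose two points $\zeta_j^+,\zeta_j^-$ with
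real part $t_j=j\delta$, within $10\delta$ of $\delta z_j+i$ and
$\delta\overline{z_j}-i$ respectively, at which $e^{-ip\theta}=a_j/|a_j|$.
Let $\nu_0$ have mass $\delta|a_j|$ at each of these two points, and let
$b,m,m^*,\Phi,H$ refer to $\nu_0$. Fix $j$ with $a_j\neq0$.
The two clusters are more than $1$ apart, so (\ref{discrete}) gives
$$\Phi(\zeta_j^+)=(\Gamma a)_j+O(v_j),\qquad
\Phi(\zeta_j^-)=(\overline\Gamma a)_j+O(v_j).$$
By (\ref{point}), $H(t_j)\geq(\Lambda-C)v_j$. Next,
\begin{equation}\label{bH}
b(t)=H(t_j)+O(v_j)\quad\mbox{for}\quad t=t_j\ \mbox{ and }\ t=t_j+\delta.
\end{equation}
Indeed, in the band $|t-t_j|\leq\delta$ we have
$|\nabla\Phi|\leq C\rho v_j$ by (\ref{k}), and
$$K*\nu_0\leq\re(e^{ip\theta}\Phi)+Cv_j$$
by (\ref{K}). This gives the upper bound in (\ref{bH}). The reverse
inequality, with $-Cv_j$, holds at distance at least $\delta$ from the
atoms. Let $\xi$ be a point where $H(t_j)$ is attained. On each of the two
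circles in (\ref{bH}), the points with $e^{ip\theta}\Phi(\xi)>0$ are spaced
$2\pi/p$ apart, and at most two of them are closer than $\delta$ to an atom.
Evaluating at one of the others, within $C\delta$ of $\xi$, we get
the lower bound.

We also have
$$m(t_j)+m^*(t_j)=2\sum_{l\leq j}(1+j-l)e^{-(j-l)}|a_l|\leq Cv_j.$$
So for large $\rho$
$$b(t_j)>c\Lambda\bigl(m(t_j)+m^*(t_j)\bigr),\qquad
e\,b(t_j+\delta)>2b(t_j).$$
These finitely many strict inequalities persist when $\nu_0$ is replaced
by the sum $\nu$ of its translates by all integer multiples of a
sufficiently large $T$. For the potential $u$ of $\nu$ they say that
$$B_u(r)>c\Lambda\bigl(n_u(r)+\rho N_u(r)\bigr),\qquad
B_u(re^\delta)>2B_u(r)$$
at every jump $r$ of $n_u$. As $B_u$ is increasing and convex in $\log r$,
the second inequality implies $B_u(re^{s\delta})\geq(1+s)B_u(r)/2$ for all
$s\geq0$. Until the next jump, the value of $n_u+\rho N_u$ at $re^{s\delta}$
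is at most $1+s$ times its value at $r$. Hence (\ref{goal}) holds with
\begin{equation}\label{first}
A_1=2c_0\sqrt L,
\end{equation}
where $c_0>0$ is absolute. This is sufficient if $1/\eta\leq c_0\sqrt L$.

\step{7. The second example.}
Now let $1/\eta>c_0\sqrt L$. By Brouwer's theorem there is $y\in[0,1]^J$
such that, with $x=\mathbf1+y$,
\begin{equation}\label{fixed}
y_j=\min\left\{1,\ \frac\eta2\bigl(\varepsilon\re(\Gamma x)_j\bigr)^+\right\},
\qquad0\leq j<J.
\end{equation}
Let $Y$ be the average of the $y_j$. Denote by $x(t),y(t)$ the
$J\delta$-periodic functions equal to $x_j,y_j$ on $[j\delta,(j+1)\delta)$.

For each integer $s$ we form a block of $J$ segments. The $j$-th segment is
$$(sJ+j)\delta\leq t<(sJ+j+1)\delta,\qquad\theta=\theta_{s,j},$$
where $\theta_{s,j}$ is the least multiple of $2\pi/p$ exceeding
$(-1)^s+\delta\im z_j$. Let $\nu$ be the measure $x(t)\,dt$ on the union of
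all blocks. It has period $2J\delta$, we have $e^{ip\theta}=1$ on its
support, and
$$m=1+y*\phi,\qquad m^*=1+y*\phi*\phi.$$
Put $\Phi=k*\nu$ and $\Psi(t)=\max_\theta\varepsilon\re\Phi(t+i\theta)$.
By (\ref{k}), $\Phi$ and $\Psi$ have Lipschitz constants at most $C\rho$.
Different blocks are at least $1/40$ apart, so (\ref{discrete}) gives
$\Phi=(\Gamma x)_j+O(1)$ on the $j$-th segment of each block.
Also $\Phi=0$ for $\theta=\pi$, so $\Psi\geq0$. Thus (\ref{fixed}) implies
$\Psi\geq2y/\eta-C$. Convolution with $\phi$ or $\phi*\phi$ changes $\Psi$
by $O(1)$, and so
$$\Psi\geq\frac2\eta\bigl(\max(m,m^*)-1\bigr)-C.$$

Fix $t$. Among the points $t+i\theta$ with $e^{ip\theta}=\varepsilon$, at
most three are closer than $\delta$ to the support of $\nu$. Choose one of
the others within $C\delta$ of a point where $\Psi(t)$ is attained.
Then (\ref{K}) gives
$$b(t)\geq\ell*\phi*x(t)+\Psi(t)-C.$$
The function $x-1-Y$ has a primitive bounded by $1$, and $\ell$ has total
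variation $2$. Hence $\ell*\phi*x=(1+Y)/\eta+O(1)$. Since $1+Y\leq2$ and
$m\geq1$, we conclude that (\ref{goal}) holds with
\begin{equation}\label{second}
A_1=(1+Y)/\eta-C.
\end{equation}

It remains to estimate $Y$ from below. Apply (\ref{H}) to a single block
carrying an arbitrary density $y'\in[0,1]^J$. Together with
(\ref{discrete}) this gives
\begin{equation}\label{third}
\frac1J\sum_j|(\Gamma y')_j|^3\leq C+CL^{3/2}\,\frac1J\sum_jy'_j.
\end{equation}
By (\ref{cantor}), (\ref{third}) with $y'=\mathbf1$, and H\"older's
inequality, we have $|(\Gamma\mathbf1)_j|\geq c\sqrt L$ for at least $cJ$
indices. The set $\{z_j\}$ is invariant under rotation by a right angle
about its center, and this rotation multiplies $(\Gamma\mathbf1)_j$ by $-i$.
So there is an absolute $c_1>0$ such that
$\varepsilon\re(\Gamma\mathbf1)_j\geq2c_1\sqrt L$ for at least $2c_1J$
indices.

If $Y$ is less than a suitable absolute constant and $\rho$ is large, then
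(\ref{third}) with $y'=y$ shows that $|(\Gamma y)_j|>c_1\sqrt L$ for at most
$c_1J$ indices. Then (\ref{fixed}) gives
$y_j\geq\min\{1,c_1\eta\sqrt L/2\}$ for at least $c_1J$ indices.
So in any case $Y\geq c\min\{1,\eta\sqrt L\}$. As $1/\eta>c_0\sqrt L$,
the constant (\ref{second}) is at least $1/\eta+c\sqrt L$ for large $\rho$.
Together with (\ref{first}), this proves the Theorem.
\vspace{.1in}

\noindent
{\em Corollary.} For all non-integer $\rho>1$, the ratio of $P(\rho)$ to
$$\frac1{|\sin\pi\rho|}+\sqrt{\log\rho}$$
lies between two positive absolute constants. In particular, the estimate
of Shea and Wainger does not extend to arbitrary zeros with any absolute
constant.

For $\rho\leq\rho_0$ the lower bound here comes from Lindel\"of's functions.
\vspace{.1in}

\noindent
{\em Remark.} The Theorem does not give the exact value of $P(\rho)$ for
any $\rho>1$. This value is always greater than $\pi/|\sin\pi\rho|$.
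Indeed, take the zeros $j^{1/s}$ with $s=\rho/(1+i\alpha)$ and small
$\alpha>0$. Then $n(r)\sim r^\rho$, and for $0<\psi<2\pi$
$$r^{-\rho}\log|f(r^{1+i\alpha}e^{i\psi})|\to
\int_0^\infty\log|E(e^{i\psi}x^{-1/s})|\,dx
=\re\frac{\pi e^{is(\psi-\pi)}}{\sin\pi s},$$
by analytic continuation of the formula for real $s$. At
$\psi=\pi+\pi q/\rho$ the right side equals
$\pi(1+\pi q\alpha+o(\alpha))/|\sin\pi\rho|$. No novelty is claimed for
this remark. Zeros on spirals were used by Hayman \cite{Ha} in the minimum
modulus problem. I also recall, without being able to supply the reference,
that J.~Miles improved on Lindel\"of's functions by a bounded factor for
large $\rho$.

\end{document}
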